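\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\A}{\mathbb{A}}
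\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cl}{\mathcal}
\newcommand{\fk}{\mathfrak}

\title{Heights of CM cycles on ball quotients via theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Gross--Zagier formula for the CM points of unitary Shimura varieties of signature $(n-1,1)$, in every dimension and with arbitrary ramification. It expresses the N\'eron--Tate height of a twisted CM cycle, in the part of the Albanese variety cut out by a Weil representation, as the central derivative of a Hecke $L$-function. For $n=3$, these cycles take the place of the toric periods that govern the dihedral long root A-packets of $G_2$, in the case where those periods all vanish. As an application, we find simple central zeros among twists of bounded conductor over all but finitely many totally real fields of any given odd degree $n\geq3$.
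\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real number field with ring of ad\`eles $\A$, let $K/F$ be a CM extension with conjugation $c$, and let $V$ be a Hermitian space of dimension $n$ over $K$. A conjugate-symplectic Hecke character $\chi$ of $K$ determines, together with some auxiliary data, a Weil representation $\omega=\omega_\infty\otimes\omega_f$ of $\U(V)(\A)$, which is realized in automorphic forms by theta series. For $n=3$, these theta series give the Howe--PS A-packets \cite{GR}. We assume that $\chi$ has weight one, as is the case for the character of a CM elliptic curve.

A maximal torus of $\U(V)$ that is compact at infinity comes from a totally real \'etale $F$-algebra $E$ of degree $n$. It is the group $T$ of norm one elements of $L=E\otimes_FK$, acting on $V\simeq L$. To a character $\xi$ of $T(F)\backslash T(\A_f)$ we attach the conjugate-symplectic character
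\[
\chi_\xi(x)=\chi(\Nm_{L/K}x)\,\xi(x^c/x)
\]
of $\A_L^\times$. If $V$ is totally definite, the theta series $\theta_\phi$ of $\phi\in\omega_f$ satisfies
\begin{equation}\label{eq:coherent}
\left|\int_{T(F)\backslash T(\A_f)}\theta_\phi(t)\,\xi(t)^{-1}\,dt\right|^2=\frac{L(1/2,\chi_\xi)}{L(1,\eta)}\,\alpha(\phi).
\end{equation}
Here $\eta$ is the quadratic character of $L/E$ and $\alpha(\phi)$ is a normalized integral of matrix coefficients. This is a consequence of a formula of T. Yang \cite{Yang}. The restriction of Weil representations to maximal tori is studied in general in \cite{BFGYYZ}.

These periods are what connects the Howe--PS packets with the group $G_2$. Alonso, He, Ray and Roset \cite{AHRR} constructed the local dihedral long root A-packets of $G_2$ as exceptional theta lifts from $\PU_3$, and showed that their Fourier coefficients, indexed by cubic algebras $E$, are toric periods with $\xi=1$. Baki\'c, Horawa, Li-Huerta and Sweeting used the global periods to prove cases of Arthur's multiplicity formula \cite{BHLS1} and of Gross's conjecture on Fourier coefficients \cite{BHLS2}. Both results assume that $L(1/2,\chi)\neq0$. Indeed, if $\tau$ is the automorphic induction of $\chi$ and $\Ind_E^F1=1\oplus\rho_E$, then
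\[
L(s,\chi\circ\Nm_{L/K})=L(s,\tau)\,L(s,\tau\otimes\rho_E),
\]
so the periods vanish for all $E$ at once when $L(1/2,\chi)=0$. It is natural to ask what replaces them. More generally, one would like an arithmetic counterpart of \eqref{eq:coherent} whenever $\chi_\xi$ has root number $-1$. In this paper we give such a counterpart for every $n$.

From now on suppose that $V$ has signature $(n-1,1)$ at one archimedean place and is positive definite at the others. Suppose also that $n\geq3$, or that $n=2$ and $V$ is anisotropic. The Shimura variety $X$ of $\U(V)$ is a union of quotients of the complex ball of dimension $n-1$. Each $\phi\in\omega_f$ now gives a holomorphic one-form $\Omega_\phi$ on $X$. For $n\geq 3$, Weil representations of this kind account for the whole Albanese variety of $X$ \cite[Theorem 1.1]{Liu}. The torus $T$ fixes a point $z$ of the ball, which gives CM points $[z,t]\in X(\Qb)$ for $t\in T(\A_f)$. Every CM point of $X$ arises from some $T$, up to Hecke translation.

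For an abelian variety $A$ over $\Qb$, a class $\Omega\in H^1(A(\C),\C)$ and a point $x\in A(\Qb)$, we define in Section~\ref{sec:integrals} an element $[\Omega,x]$ of an inner product space $\cl M$. It is a functorial version of the abelian integral $\int_0^x\Omega$ that remembers the height of $x$. For instance, if $A$ is a CM elliptic curve and $\Omega$ is holomorphic, then $\|[\Omega,x]\|^2$ is $\frac12\|\Omega\|^2$ times the N\'eron--Tate height of $x$. The form $\Omega_\phi$ has a canonical primitive $I_\phi:X(\Qb)\to\cl M$, and the arithmetic toric period is
\[
P(\phi,\xi)=\int_{T(F)\backslash T(\A_f)}I_\phi([z,t])\,\xi(t)^{-1}\,dt\in\cl M.
\]
This integral is a finite sum. Let $L_0$ be the simple factor of $L$ that acts nontrivially on the line $z$, so that $L_0=L$ when $E$ is a field. Our main theorem is the following.

\begin{theorem}\label{thm:main}
With the normalizations of Sections~\ref{sec:theta} and~\ref{sec:integrals}, we have:
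\begin{enumerate}
\item For every $\phi\in\omega_f$,
\begin{equation}\label{eq:main}
[L_0:\Q]\cdot\|P(\phi,\xi)\|^2=\frac{L'(1/2,\chi_\xi)}{L(1,\eta)}\,\alpha(\phi).
\end{equation}
\item If $\alpha$ is not identically zero, then $L(1/2,\chi_\xi)=0$.
\item Let $E$ be a field of degree $n\geq3$ over $F$. Then $L(s,\chi_\xi)$ has a simple zero at $s=1/2$ if and only if $P(\,\cdot\,,\xi)\neq0$ for some $T$-invariant Hermitian form on $L$ of the above signature.
\end{enumerate}
\end{theorem}

There is no hypothesis on the level, on the ramification of $K$, $E$, $\chi$ or $\xi$, or on the Galois group of $E$. For $n=3$, $\xi=1$ and $L(1/2,\chi)=0$, the derivative in \eqref{eq:main} is $L'(1/2,\tau)L(1/2,\tau\otimes\rho_E)$. Thus the central values in Gross's conjecture reappear as heights on a Picard modular surface (Corollary~\ref{cor:G2}).

An important feature of \eqref{eq:main} is that $X$ depends on $E$ only through the isometry class of $V$. A single variety therefore sees central derivatives over infinitely many totally real fields. This leads to the following result. Write $d_E$ for the absolute discriminant of $E$, and let $T(N)$ be the group of norm one elements of $\widehat{\cl O}_L^\times$ that are congruent to $1$ modulo $N$.

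\begin{theorem}\label{thm:nonvanishing}
Fix $K/F$, $\chi$, an integer $n\geq3$ and a finite place $v_1$ of $F$. There are positive integers $N$ and $C$ with the following property. Let $E$ be a totally real field of degree $n$ over $F$ with $d_E>C$, having a place above $v_1$ that does not split in $L=EK$. Consider the characters $\xi$ of the finite group $T(F)\backslash T(\A_f)/T(N)$ for which $L(s,\chi_\xi)$ has a simple zero at $s=1/2$. Then:
\begin{enumerate}
\item There are at least $C^{-1}\log d_E$ such characters.
\item They generate a subgroup of index at most $C$ in the group of all characters.
\end{enumerate}
If $n$ is odd and $v_1$ does not split in $K$, the condition at $v_1$ holds for every $E$.
\end{theorem}

The difficulty in proving Theorem~\ref{thm:main} is that $X$ has dimension $n-1$ and that, for a general field $E$, the point $z$ lies on no Shimura curve in $X$. We avoid intersection theory on $X$ by enlarging $V$. Suppose for simplicity that $E$ is a field, and add to $V$ a totally positive Hermitian line $V'$ over $L$. The ball quotient of dimension $2n-1$ attached to $V\oplus V'$ contains both $X$ and a Shimura curve over $E$, and the two meet at $z$. We then use two facts:
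\begin{itemize}
\item The one-forms of the large variety restrict on $X$ to the forms $\Omega_\phi$, multiplied by values of theta series of $V'$. On the curve they restrict to dihedral forms of weight two.
\item Canonical primitives are compatible with both restrictions.
\end{itemize}
It follows that $P(\phi,\xi)$ is a Heegner point divided by a toric period of $V'$. The theorem of Yuan, Zhang and Zhang \cite{YZZ} computes the height of the numerator in terms of a product of two Hecke $L$-functions, and \eqref{eq:coherent} shows that the denominator cancels one of them. Theorem~\ref{thm:nonvanishing} then follows from R\'emond's quantitative form of the Mordell--Lang conjecture \cite{Rem}, once we know that the forms $\Omega_\phi$ separate $2$-jets at some finite level.

Let us describe the relation with earlier work. All the arithmetic intersection theory that we use is contained in \cite{YZZ}, which generalizes \cite{GZ}. The case $E=F\times F$ of our formula is a reformulation of that theorem for unitary curves, in the spirit of \cite{Xue}. Adding a definite space and dividing by its theta series is the embedding trick of Borcherds \cite{Bor}, which was applied to special cycles in \cite{YZZ09,Kud21}. Factoring a Rankin--Selberg $L$-function by means of an auxiliary Hecke character is a standard device; see for example \cite{BDP}. The new point is that, after the embedding trick, a CM point of arbitrary type lies on a Shimura curve over a larger base field. Big CM points have been studied through their intersections with arithmetic divisors \cite{BKY,BHKRY}, and small CM points through their heights for the Hodge bundle \cite{Guo}. Those quantities are different from heights in the Albanese variety, which we have not found computed before in dimension greater than one. Liu \cite{Liu} conjectures a formula for other cycles built from the same Albanese varieties.

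Concerning Theorem~\ref{thm:nonvanishing}, Burungale and Tian \cite{BT} proved horizontal non-vanishing for Heegner points when the totally real field is fixed and the CM extension varies. L. Yang \cite{LYang} obtained first moment formulas for central derivatives of canonical Hecke $L$-functions. The use of Mordell--Lang to show independence of special points goes back at least to \cite{BP}.

The paper is organized as follows. Section~\ref{sec:theta} fixes the Weil representations and constructs the forms $\Omega_\phi$. Section~\ref{sec:integrals} defines $\cl M$ and the canonical primitives, and recalls the formula of \cite{YZZ}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:heights} and Theorem~\ref{thm:nonvanishing} in Section~\ref{sec:nonvanishing}.

\section{Theta correspondence for unitary groups}\label{sec:theta}

In Section~\ref{ss:definitions} we fix our conventions for Weil representations. Section~\ref{ss:rallis} recalls the two inner product formulas that we need, and Section~\ref{ss:forms} constructs holomorphic one-forms from theta series. We view $\Qb$ as a subfield of $\C$ and write $[H]=H(F)\backslash H(\A)$. Our $L$-functions have no archimedean factors. The letter $S$ denotes a sufficiently large finite set of finite places of $F$, outside which all data are unramified. A superscript $S$ removes the Euler factors above $S$, and a subscript $S$ keeps only those.

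\subsection{Definitions}\label{ss:definitions}

Fix a nontrivial character $\psi$ of $\A/F$ and a skew-Hermitian line $W$ over $K$. Let $\chi$ be a character of $\A_K^\times/K^\times$ whose restriction to $\A^\times$ is the quadratic character of $K/F$. We assume that $\chi$ has \emph{weight one}: for each archimedean place $v$ of $F$ there is an embedding $\iota_v:K\to\C$ above $v$ with $\chi_v(x)=|\iota_v(x)|/\iota_v(x)$.

Let $V$ be a Hermitian space of dimension $n$, let $G=\U(V)$ and let $Z$ be the center of $G$. The data $(\psi,W,\chi)$ define a Weil representation $\omega=\omega_V$ of $G(\A)$ \cite{Kud94}. It is obtained by restriction from the unitary group of the doubled space, on which an element $a$ of a Siegel Levi subgroup acts by $\chi(\det a)$ times its natural unitary action. In a Schr\"odinger model $\cl S(\A^n)$, we use the inner product given by the Tamagawa measure and the $G(F)$-invariant functional $\theta(\Phi)=\sum_{x\in F^n}\Phi(x)$. Shrinking the support of $\phi\in\omega_f$ around a rational point shows that
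\begin{equation}\label{eq:separation}
\theta(\phi_\infty\otimes\phi)=0\text{ for all }\phi\in\omega_f\quad\Longrightarrow\quad\phi_\infty=0.
\end{equation}

The description by Siegel Levi subgroups gives two compatibilities, both of which respect $\theta$ and the inner products.
\begin{enumerate}
\item[(a)] The restriction of $\omega_{V\oplus V'}$ to $\U(V)\times\U(V')$ is $\omega_V\boxtimes\omega_{V'}$.
\item[(b)] Let $E/F$ be a totally real field extension, let $L=EK$, and let $V$ be a Hermitian space over $L$, viewed over $K$ by means of $\Tr_{L/K}$. Then the restriction of $\omega_V$ to the $L$-linear unitary group is the Weil representation attached to $(\psi\circ\Tr_{E/F},W\otimes_KL,\chi\circ\Nm_{L/K})$.
\end{enumerate}

If $v$ splits in $K$, write $\chi_v=(\chi_v',\chi_v'^{-1})$ and identify $G(F_v)$ with $\GL_n(F_v)$ by the first factor. Then $\omega_v$ is realized on $\cl S(F_v^n)$ by
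\begin{equation}\label{eq:split}
\omega_v(g)\phi(x)=\chi_v'(\det g)\,|\det g|^{1/2}\phi(xg).
\end{equation}
If $v$ is archimedean, write $V\otimes_{K,\iota_v}\C=V^+\oplus V^-$ with $V^+$ positive and $V^-$ negative. We say that $W$ is \emph{adapted} to $\chi$ if, for all such $v$, the Fock model of $\omega_v$ is
\begin{equation}\label{eq:fock}
\Sym(V^+)\otimes\Sym\big((V^-)^*\big)\otimes(\det V^-)^{-1}
\end{equation}
as a representation of $\U(V^+)\times\U(V^-)$. By the usual description of the Fock model \cite{KV}, this holds for exactly one of the two isometry classes of $W_v$. We fix an adapted $W$. The data in (b) are then again of weight one and adapted. If $V$ is totally positive, $\omega_\infty$ contains a unique invariant line. We fix a unit vector $\phi^\circ$ in it and put $\theta_\phi(g)=\theta(\phi^\circ\otimes\omega(g)\phi)$ for $g\in G(\A_f)$.

\subsection{The Rallis inner product formula}\label{ss:rallis}

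Let $E$ be a totally real \'etale $F$-algebra with $r$ simple factors, and let $T$ be the norm one torus of $L=E\otimes_FK$ over $E$, viewed as a group over $F$. We give $T(\A)$ its Tamagawa measure and $T(F_\infty)$ volume one. Thus $T(F)\backslash T(\A_f)$ has volume $2^r$. We normalize the measure on $T(F_S)$ by giving volume one to the maximal compact subgroup outside $S$. These conventions apply in particular to $Z$.

For $\lambda\in E^\times$, let $V_\lambda$ be the space $L$ with the Hermitian form $\Tr_{L/K}(\lambda xy^c)$, so that $T\subset\U(V_\lambda)$. For a character $\xi$ of $T(F)\backslash T(\A_f)$ and $\phi\in\omega_f$, we define
\[
\alpha(\phi)=\frac{L_S(1,\eta)}{L_S(1/2,\chi_\xi)}\int_{T(F_S)}\langle\omega(t)\phi,\phi\rangle\,\xi(t)^{-1}\,dt.
\]
By (a), (b) and \eqref{eq:split}, the integral converges absolutely and $\alpha$ does not depend on $S$. The $L$-functions are the products of those attached to the simple factors of $E$.

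\begin{proposition}\label{prop:rallis}
Let $V$ be anisotropic of dimension $m\in\{1,2\}$, and let $\zeta$ be a character of $Z(F)\backslash Z(\A_f)$. Put $\zeta_K(x)=\zeta(x/x^c)$. Let $\phi_\infty\in\omega_\infty$ be a unit vector fixed by $Z(F_\infty)$, and for $\phi\in\omega_f$ set
\[
f(g)=\int_{[Z]}\theta\big(\omega(ug)(\phi_\infty\otimes\phi)\big)\zeta(u)^{-1}du,\qquad(\phi,\phi')_\zeta=\int_{Z(F_S)}\langle\omega(u)\phi,\phi'\rangle\zeta(u)^{-1}du.
\]
Then, with $\eta$ the quadratic character of $K/F$, the mean value of $|f|^2$ on $[G]$ is
\[
m\cdot\frac{L^S(m/2,\chi^m\zeta_K^{-1})}{L^S(m,\eta^m)}\,(\phi,\phi)_\zeta.
\]
\end{proposition}

\begin{proof}
This is the Rallis inner product formula for lifts from $\U_1$; we recall the constant. By the Siegel--Weil formula \cite{Ich04,Ich07}, the mean over $[G]$ of the doubled theta kernel is $\kappa^{-1}$ times an Eisenstein series on $\U(1,1)$, where $\kappa=2$ for $m=1$ and $\kappa=1$ for $m=2$. Integrating over $[Z]\times[Z]$ unfolds to $\vol([Z])=2$ times the doubling integral over $Z(\A)$. Its unramified factors are those displayed, and $2/\kappa=m$.
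\end{proof}

Applying the case $m=1$ over each simple factor of $E$ gives \eqref{eq:coherent} for totally positive $\lambda$.

\subsection{Theta one-forms}\label{ss:forms}

Let $V$ have signature $(n-1,1)$ at an archimedean place $v_0$ and be positive at the others, with $n\geq3$ or with $n=2$ and $V$ anisotropic. Let $\cl D$ be the ball of negative lines in $V\otimes_{K,\iota_{v_0}}\C$. For a neat open compact subgroup $U\subset G(\A_f)$, the quotient
\[
X_U=G(F)\backslash\cl D\times G(\A_f)/U
\]
is a smooth Shimura variety, which we consider over $\Qb$. We write $X$, or $X(V)$, for the tower of these varieties.

Fix $z\in\cl D$, with stabilizer $\cl K\subset G(F_\infty)$. The holomorphic tangent space at $z$ is $\fk p^+=\Hom(z,z^\perp)$, which we equip with the Hilbert--Schmidt norm. By \eqref{eq:fock}, the $\cl K$-types of the $Z(F_\infty)$-invariant part of $\omega_\infty$ are
\begin{equation}\label{eq:Ktypes}
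\Sym^a\fk p^+,\qquad a\geq1,
\end{equation}
each with multiplicity one. Hence there is a $\cl K$-equivariant isometry $j:\fk p^+\to\omega_\infty$, unique up to a scalar of absolute value one. This scalar, and the choice of $z$, have no effect on our results.

\begin{definition}
For $\phi\in\omega_f$, let $\Omega_\phi$ be the $(1,0)$-form on $X$ given by
\[
\Omega_\phi(gz,h)(g_*p)=\theta\big(\omega(g)j(p)\otimes\omega(h)\phi\big),\qquad g\in G(F_\infty),\ h\in G(\A_f),\ p\in\fk p^+.
\]
\end{definition}

\begin{lemma}
The form $\Omega_\phi$ is closed and holomorphic, and it extends holomorphically to a smooth compactification of $X_U$ for every neat $U$ fixing $\phi$.
\end{lemma}

\begin{proof}
Let $\fk p=\fk p^+\oplus\fk p^-$ be the complexified tangent space. The form $d\Omega_\phi$ comes from an element of $\Hom_{\cl K}(\wedge^2\fk p,\omega_\infty)$. None of the types \eqref{eq:Ktypes} occurs in $\wedge^2\fk p^+$, $\fk p^+\otimes\fk p^-$ or $\wedge^2\fk p^-$. Hence $\Omega_\phi$ is closed, and so holomorphic.

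If $X_U$ is not compact, then $n\geq3$. A neighbourhood of a cusp is a punctured disc bundle in an anti-ample line bundle $\cl L$ on an abelian variety of dimension $n-2\geq1$. A loop in a fibre is torsion in homology, so the local primitives of $\Omega_\phi$ have Laurent expansions along the fibres. For $k\neq0$, the $k$-th coefficient is a global section of $\cl L^{-k}$, and it vanishes for $k<0$. Thus $\Omega_\phi$ extends to the toroidal compactification.
\end{proof}

\section{Abelian integrals and their heights}\label{sec:integrals}

In Section~\ref{ss:M} we attach a height to an abelian integral, in a way that does not involve a polarization. This is what allows us to compare varieties of different dimensions. In Section~\ref{ss:primitives} we construct the primitives $I_\phi$, and in Section~\ref{ss:YZZ} we state the formula of \cite{YZZ} in the form that we will use.

\subsection{The space $\cl M$}\label{ss:M}

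For an abelian variety $A$ over $\Qb$, put
\[
H(A)=H^1(A(\C),\C),\qquad M(A)=A(\Qb)\otimes_\Z\C,\qquad R(A)=\End(A)\otimes_\Z\C.
\]
The semisimple algebra $R(A)$ acts on $M(A)$ on the left and on $H(A)$ on the right. We define
\[
\cl M=\bigoplus_{A_0}H(A_0)\otimes_{R(A_0)}M(A_0),
\]
where $A_0$ runs over the simple abelian varieties up to isogeny. By Poincar\'e reducibility, the tautological pairings extend uniquely to bilinear maps $[\ ,\ ]:H(A)\times M(A)\to\cl M$ such that
\[
[h^*\Omega,x]=[\Omega,hx]\qquad\text{for all }h\in\Hom(A,A')\otimes\C.
\]
The spaces $H(A)$, $M(A)$ and $\cl M$ have evident $\Q$-structures, and the pairings are defined over $\Q$.

A polarization of $A$ gives inner products on $M(A)$ and $H(A)$. On $M(A)$ we use the Hermitian extension of the absolute N\'eron--Tate pairing attached to the Poincar\'e bundle. On $H(A)$ we use the Hodge metric dual to the Riemann form, divided by $2\pi$. For the Jacobian of a curve $Y$ and a holomorphic form $\Omega$, this means that $\|\Omega\|^2=\frac{i}{2\pi}\int_Y\Omega\wedge\overline\Omega$. The Rosati adjoint $h\mapsto h^\dagger$, extended antilinearly, is the adjoint for both inner products.

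Let $e\in R(A)$ be a minimal self-adjoint idempotent. The pairing identifies $e^*H(A)\otimes_\C eM(A)$ with the summand of $\cl M$ belonging to one simple factor of one algebra $R(A_0)$. We give this summand the tensor product inner product, and we declare distinct summands orthogonal.

This is well defined. Suppose that a polarized $A'$ and an idempotent $e'$ give the same summand. Then $e'(\Hom(A,A')\otimes\C)e$ is a line. By positivity of the Rosati involution, it contains an element $h$ with $h^\dagger h=e$ and $hh^\dagger=e'$. The maps $h$ and $h^*$ are isometries between the relevant spaces, and $[h^*\Omega,x]=[\Omega,hx]$.

\begin{lemma}\label{lem:M}
Let $\Omega\in H(A)$.
\begin{enumerate}
\item For $x\in A(\Qb)$, we have $[\Omega,x]=0$ if and only if $\Omega$ vanishes on the smallest abelian subvariety containing a nonzero multiple of $x$.
\item If $e\in R(A)$ acts on $H(A)$ as the orthogonal projection onto the line $\C\Omega$, then $\|[\Omega,x]\|=\|\Omega\|\cdot\|ex\|$ for all $x\in M(A)$.
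\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that the subvariety is $A$ and that $A$ is a product of powers of non-isogenous simple varieties $A_0$. The coordinates of $x$ in each power are linearly independent over $\End(A_0)\otimes\Q$, which gives the claim. For (2), the action of $R(A)$ on $H(A)$ is faithful. So $e$ is a minimal self-adjoint idempotent, and $[\Omega,x]=[\Omega,ex]$.
\end{proof}

\subsection{Canonical primitives}\label{ss:primitives}

Let $Y$ be a smooth variety over $\Qb$ and let $\Omega$ be a holomorphic one-form on a smooth compactification of $Y$. A \emph{primitive} of $\Omega$ is a function $I:Y(\Qb)\to\cl M$ such that
\[
I(x)-I(y)=[\Omega,x-y]
\]
whenever $x$ and $y$ lie in the same connected component. The right-hand side is computed in the Albanese variety of the compactified component. Primitives exist, they are unique up to locally constant functions, and they pull back to primitives under morphisms.

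\begin{proposition}\label{prop:primitive}
Let $\cl C$ be the space of functions $X(\Qb)\to\cl M$ that factor through $\pi_0(X_U)$ for some $U$. Then:
\begin{enumerate}
\item Every $G(\A_f)$-equivariant linear map $\omega_f\to\cl C$ is zero.
\item There is a unique $G(\A_f)$-equivariant linear map $\phi\mapsto I_\phi$ such that $I_\phi$ is a primitive of $\Omega_\phi$ at finite level.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a finite place $v$ that splits in $K$, and let $\fk a$ be the annihilator of $\omega_v$ in the Bernstein center of $\GL_n(F_v)$. By \eqref{eq:split} and the Mellin transform, $\omega_v$ embeds in a product of representations induced from characters $(\chi'_v\circ\det)\boxtimes\mu$ of $\GL_{n-1}\times\GL_1$. Thus $\fk a$ contains every element that vanishes on the closed set of cuspidal supports
\[
\big(\chi_v'|\ |^{(n-2)/2},\dots,\chi_v'|\ |^{(2-n)/2},\mu\big),\qquad\mu\in\Hom(F_v^\times,\C^\times).
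\]
This set does not contain the cuspidal support of a unitary character of $\GL_n(F_v)$, whose exponents all lie in $\frac{n-1}{2}+\Z$. By strong approximation, $\GL_n(F_v)$ acts on $\cl C^U$ through finitely many characters of finite order. Hence, for each $U$, some $a_U\in\fk a$ acts as the identity on $\cl C^U$. This proves (1), and with it the uniqueness in (2).

The pairs $(\phi,I)$, with $I$ a primitive of $\Omega_\phi$ at some finite level, form a smooth representation $\cl P$. It sits in an exact sequence $0\to\cl C\to\cl P\to\omega_f\to0$. The subrepresentation $\cl P[\fk a]$ killed by $\fk a$ meets $\cl C$ trivially. If $p\in\cl P^U$, then $p-a_Up$ has the same image in $\omega_f$ as $p$. It is killed by every $b\in\fk a$, because $bp\in\cl C^U$. Therefore $\cl P[\fk a]\to\omega_f$ is an isomorphism, and its inverse is the required map.
\end{proof}

\begin{remark}\label{rmk:hodge}
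Let $n=2$. There is a unique primitive of $\Omega_\phi$ whose sum over a canonical divisor of each component of $X_U$ is zero. It is compatible with \'etale covers, and it is linear and equivariant in $\phi$. Hence it is $I_\phi$.
\end{remark}

\subsection{Results of Yuan--Zhang--Zhang}\label{ss:YZZ}

Let $B\supset K$ be a quaternion division algebra over $F$ that is split at $v_0$ and at no other archimedean place. Let $Y$ be the Shimura curve of $B^\times$ at a sufficiently small level $U$. Let $J$ be its Jacobian, and let $\vol(Y)$ be its volume for the measure $dx\,dy/2\pi y^2$. Let $z$ be the fixed point of $K^\times$ in the upper half plane.

Let $\sigma$ be an automorphic representation of $B^\times(\A)$ such that $\sigma_{v_0}$ is the discrete series of weight two with trivial central character, and $\sigma_v$ is trivial at the other archimedean places. A nonzero vector $\mathbf v\in\sigma_f^U$ determines a holomorphic and an antiholomorphic one-form on $Y$. Let $e_{\mathbf v}\in R(J)$ be the Hecke operator that projects $H(J)$ orthogonally onto the plane they span.

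Let $\vartheta$ be a finite order Hecke character of $K$ whose restriction to $\A^\times$ is the inverse of the central character of $\sigma$. We define $\cl Z\in M(J)$ to be twice the mean, over $a\in K^\times\backslash\A_{K,f}^\times$, of
\[
\vartheta(a)\big([z,a]-\kappa_a\big).
\]
Here $\kappa_a$ is the canonical class of the component of $[z,a]$, scaled to have degree one. We measure $K^\times/F^\times$ by identifying it with the norm one torus through $a\mapsto a^c/a$.

\begin{theorem}[{\cite[Theorem 1.2]{YZZ}}]\label{thm:YZZ}
With this notation,
\[
[F:\Q]\vol(Y)\,\|e_{\mathbf v}\cl Z\|^2=\frac{\zeta_F^S(2)\,(L^S)'(1/2,\sigma,\vartheta)}{L^S(1,\eta)\,L^S(1,\sigma,\Ad)}\int_{K_S^\times/F_S^\times}\frac{\langle\sigma(a)\mathbf v,\mathbf v\rangle}{\langle\mathbf v,\mathbf v\rangle}\,\vartheta(a)\,da.
\]
If the integral is nonzero, then $L(s,\sigma,\vartheta)$ has root number $-1$.
\end{theorem}

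\begin{proof}
We explain the translation. Let $A$ be the simple quotient of $J$ over $F$ attached to $\sigma$, with a polarization. Regard $\mathbf v$ as an element $h$ of the appropriate eigenspace of $\End_F(A)$ in $\Hom_F(J,A)\otimes\C$. Then $hh^\dagger$ is a positive scalar on that eigenspace, and $e_{\mathbf v}=h^\dagger h/hh^\dagger$.

We apply the formula of \cite{YZZ} to $h$ and its complex conjugate. Their duality pairing is $hh^\dagger/\vol(Y)$. The Heegner points there are defined with a probability measure and the heights are relative to $F$, so the height pairing is $\frac14[F:\Q]\,hh^\dagger\|e_{\mathbf v}\cl Z\|^2$. The other side of their formula is, in terms of complete $L$-functions,
\[
\frac{\zeta_F(2)L'(1/2,\sigma,\vartheta)}{4L(1,\eta)^2L(1,\sigma,\Ad)}
\]
times the product of normalized local integrals, taken for $L(1,\eta)$ times the Tamagawa measure. Cancelling the normalizing factors at $S$ and at infinity gives the statement. The assertion about the root number is the theorem of Tunnell and Saito; see also \cite[\S1.2]{CST}.
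\end{proof}

\section{Heights of CM cycles}\label{sec:heights}

In this section we prove Theorem~\ref{thm:main}. Section~\ref{ss:plane} treats the case $E=F\times F$, and Section~\ref{ss:seesaw} reduces the general case to this one, over a larger base field. In Section~\ref{ss:criterion} we deduce the non-vanishing criterion and return to $G_2$.

Let $V=V_\lambda$, where $\lambda\in E^\times$ is negative at exactly one archimedean place $w_0$ of $E$, lying above $v_0$. The corresponding eigenline of $L$ is the point $z\in\cl D$ fixed by $T$. We write $E=E_0\times E_1$, where $E_0$ is the field of which $w_0$ is a place and $E_1$ may be zero. Accordingly, we write
\[
V=V_0\oplus V_1,\qquad T=T_0\times T_1,\qquad\xi=\xi_0\boxtimes\xi_1,\qquad\chi_\xi=(\chi_0,\chi_1).
\]

\subsection{The case of a Hermitian plane}\label{ss:plane}

\begin{proposition}\label{prop:plane}
Points (1) and (2) of Theorem~\ref{thm:main} hold if $E=F\times F$.
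\end{proposition}

\begin{proof}
In this proof $\eta$ denotes the quadratic character of $K/F$, so the denominator in \eqref{eq:main} is $L(1,\eta)^2$. Put $\zeta=\xi_0\xi_1$, so that $\chi^2\zeta_K^{-1}=\chi_0\chi_1$. Let $\Omega$ and $I$ be the integrals of $\zeta(u)^{-1}\Omega_{\omega(u)\phi}$ and $\zeta(u)^{-1}I_{\omega(u)\phi}$ over $Z(F)\backslash Z(\A_f)$. Since $T=T_0\times Z$, we have
\begin{equation}\label{eq:Pplane}
P(\phi,\xi)=\int_{T_0(F)\backslash T_0(\A_f)}I([z,\diag(t,1)])\,\xi_0(t)^{-1}dt.
\end{equation}
The form $\Omega$ corresponds to the function $f$ of Proposition~\ref{prop:rallis} with $\phi_\infty=j(p)$, for a unit vector $p\in\fk p^+$. If $f=0$, then $I=0$ by Remark~\ref{rmk:hodge}. In that case $\phi$ is a null vector for the semidefinite form $(\ ,\ )_\zeta$, because $L^S(1,\chi_0\chi_1)\neq0$. Hence $\alpha(\phi)=0$ and there is nothing to prove. We assume from now on that $f\neq0$.

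\smallskip
\emph{Step 1: passing to a quaternion algebra.} Let $B$ be the set of $b\in\End_K(V)$ whose Hermitian adjoint is $\mathrm{tr}(b)-b$. This is a quaternion algebra over $F$ as in Section~\ref{ss:YZZ}, with reduced norm $\det$. We embed $K$ in it by $a\mapsto\diag(a^c,a)$, and we identify $\cl D$ with the upper half plane.

Let $B^+\subset B^\times(\A)$ be the group of $b$ with $\det b=yy^c$ for some $y\in\A_K^\times$. Then $by^{-1}\in G(\A)$, and by Hilbert's Theorem 90 every element of $G(\A)$ has this form. By the norm theorems of Hasse and Eichler, the elements of $B^\times(F)\cap B^+$ have determinant in $\Nm_{K/F}(K^\times)$, and $B^\times(F)B^+$ is the kernel of $\eta\circ\det$.

By Chevalley's theorem on units, $Z(F)\backslash Z(\A_f)$ injects into the group of components of $\A_K^\times/K^\times$. So $\zeta$ extends to a finite order Hecke character $\mu$ of $K$. We define an automorphic form $\tilde f$ on $B^\times(\A)$, supported on the kernel of $\eta\circ\det$, by
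\[
\tilde f(\beta b)=\mu(y)f(by^{-1}),\qquad\beta\in B^\times(F),\ b\in B^+,\ \det b=yy^c.
\]
This is well defined, since $f$ has central character $\zeta$. It corresponds to a holomorphic one-form $\tilde\Omega$ on $Y$. This form is supported on the union $Y^+$ of the components on which $\eta\circ\det=1$, which is half of $Y$. All the points $[z,a]$ lie on $Y^+$.

For a finite ad\`ele $b\in B^+$, the form $\tilde\Omega$ on $\cl D\times\{b\}$ is $\mu(y)$ times $\Omega$ on $\cl D\times\{by^{-1}\}$. The corresponding components of $Y$ and $X_U$ have a common \'etale cover, given by a congruence subgroup of $\SU(V)(F)$. Since the genera are at least two, the covering maps are defined over $\Qb$. Put $\vartheta(a)=\mu(a)^{-1}\xi_0(a/a^c)$. For $b=\diag(a^c,a)$ we can take $y=a$, and then $by^{-1}=\diag(a^c/a,1)$. Therefore \eqref{eq:Pplane} and Remark~\ref{rmk:hodge} give
\begin{equation}\label{eq:PZ}
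P(\phi,\xi)=[\tilde\Omega,\cl Z].
\end{equation}

\smallskip
\emph{Step 2: the representation generated by $\tilde f$.} Put $\rho=\chi\mu^c$. Let $v\notin S$ split in $K$, and write $\mu_v=(\mu',\mu'')$. By \eqref{eq:split}, $f$ has the Satake parameter of $\Ind(\chi_v'\boxtimes\mu'\mu''^{-1}\chi_v'^{-1})$. Taking $y=(1,\det b)$, we see that $\tilde f$ has that of $\Ind(\chi_v'\mu''\boxtimes\chi_v'^{-1}\mu')$. This is the local component of the automorphic induction of $\rho$.

Let $\sigma$ be any irreducible constituent of the representation generated by $\tilde f$. The nonsplit places contribute to $L^S(s,\sigma,\rho^{-1})$ an Euler product that converges absolutely near $s=1$. So this $L$-function has a pole at $s=1$, as does $L^S(s,1_K)L^S(s,\rho^c/\rho)$. Hence $\sigma$ corresponds under Jacquet--Langlands to the automorphic induction of $\rho$. By multiplicity one, $\tilde f$ lies in $\sigma$. Let $\mathbf v\in\sigma_f$ be its finite part. We have $\rho\vartheta=\chi_1$, $\rho^c\vartheta=\chi_0^c$ and $\rho/\rho^c=\chi_0\chi_1$. Thus
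\begin{equation}\label{eq:factor}
L(s,\sigma,\vartheta)=L(s,\chi_0)L(s,\chi_1),\qquad L(s,\sigma,\Ad)=L(s,\eta)L(s,\chi_0\chi_1).
\end{equation}

\smallskip
\emph{Step 3: the height of \eqref{eq:PZ}.} The antiholomorphic form attached to $\mathbf v$ is obtained by translating $\tilde f$ by an element of $B_{v_0}^\times$ of negative determinant. It is therefore supported on $Y\smallsetminus Y^+$. Let $e^+\in R(J)$ be the projection onto the Jacobian of $Y^+$. Then $e_{\mathbf v}e^+$ acts on $H(J)$ as the orthogonal projection onto $\C\tilde\Omega$. Since $e^+\cl Z=\cl Z$, Lemma~\ref{lem:M} gives
\begin{equation}\label{eq:normP}
\|P(\phi,\xi)\|^2=\|\tilde\Omega\|^2\,\|e_{\mathbf v}\cl Z\|^2.
\end{equation}

In a coordinate $\varsigma=x+iy$ on the upper half plane, $2y\,\partial/\partial\varsigma$ is a unit tangent vector. So if $\tilde\Omega=g\,d\varsigma$, then $|\tilde f|^2=4y^2|g|^2$, and $\|\tilde\Omega\|^2/\vol(Y)$ is half the mean of $|\tilde f|^2$. Because of the support of $\tilde f$, the mean of $|\tilde f|^2$ is half the mean of $|f|^2$. Proposition~\ref{prop:rallis} now gives
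\begin{equation}\label{eq:normOmega}
\frac{\|\tilde\Omega\|^2}{\vol(Y)}=\frac12\cdot\frac{L^S(1,\chi_0\chi_1)}{\zeta_F^S(2)}\,(\phi,\phi)_\zeta.
\end{equation}
The polarized form of the same proposition shows that, for $a\in K_S^\times$ and $t=a^c/a$,
\[
\frac{\langle\sigma(a)\mathbf v,\mathbf v\rangle}{\langle\mathbf v,\mathbf v\rangle}\,\vartheta(a)=\frac{(\omega(\diag(t,1))\phi,\phi)_\zeta}{(\phi,\phi)_\zeta}\,\xi_0(t)^{-1}.
\]
Combining this with Theorem~\ref{thm:YZZ} and \eqref{eq:factor}--\eqref{eq:normOmega}, we obtain
\[
2[F:\Q]\,\|P(\phi,\xi)\|^2=\frac{(L^S)'(1/2,\chi_\xi)}{L^S(1,\eta)^2}\int_{T(F_S)}\langle\omega(t)\phi,\phi\rangle\,\xi(t)^{-1}dt.
\]
If the integral is nonzero, then $L(1/2,\chi_\xi)=0$ by Theorem~\ref{thm:YZZ}, and so $L'(1/2,\chi_\xi)=L_S(1/2,\chi_\xi)(L^S)'(1/2,\chi_\xi)$. This gives \eqref{eq:main} in all cases.
\end{proof}

\subsection{A see-saw argument}\label{ss:seesaw}

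We return to a general algebra $E$. Choose a totally positive Hermitian line $V'$ over $L_0=E_0K$ such that the plane $V_2=V_0\oplus V'$ over $L_0$ is anisotropic. This is automatic if $E_0\neq\Q$, and for $E_0=\Q$ it can be arranged at one inert prime. Let $T'$ be the unitary group of $V'$ over $E_0$. Consider the Hermitian space over $K$
\[
V^\sharp=V\oplus V'=V_2\oplus V_1.
\]
It has dimension $n+[E_0:F]\geq3$ and exactly one negative direction. We have inclusions
\[
\begin{tikzcd}[column sep=tiny, row sep=small]
&\U(V^\sharp)\arrow[dash,ld]\arrow[dash,rd]&\\
\U(V)\times T'\arrow[dash,rd]&&\U(V_2)\times T_1\arrow[dash,ld]\\
&T_0\times T_1\times T'&
\end{tikzcd}
\]
where $\U(V_2)$ is the $L_0$-linear unitary group. They induce morphisms of Shimura varieties over $\Qb$
\[
X(V)\longrightarrow X(V^\sharp)\longleftarrow X(V_2),
\]
under which the three points $[z,1]$ correspond. Here $X(V_2)$ is the curve attached to $L_0/E_0$ and the place $w_0$. We mark the objects attached to $V^\sharp$ and $V_2$ with superscripts $\sharp$ and $(2)$. By (a) and (b) of Section~\ref{ss:definitions}, $\omega_f^\sharp$ is the tensor product of the finite Weil representations of $V_0$, $V_1$ and $V'$. Let $\phi_0$, $\phi_1$ and $\phi'$ be vectors in these three spaces.

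\begin{proposition}\label{prop:seesaw}
For compatible choices of the maps $j$, we have
\[
\theta_{\phi'}(1)\,I_{\phi_0\otimes\phi_1}([z,1])=\theta_{\phi_1}(1)\,I^{(2)}_{\phi_0\otimes\phi'}([z,1]).
\]
\end{proposition}

\begin{proof}
The tangent space $\fk p^+$ of $X(V)$ at $z$ is a subspace of that of $X(V^\sharp)$, with the same norm. It is fixed by the group of archimedean points of the $K$-linear unitary group of $V'$. So the restriction of $j^\sharp$ to $\fk p^+$ is an equivariant isometry into $\omega_\infty\otimes\phi^\circ$, and we may assume that it is $j\otimes\phi^\circ$. Since $\theta$ is multiplicative,
\[
\Omega^\sharp_{\phi\otimes\phi'}\big|_{X(V)}=\theta_{\phi'}(1)\,\Omega_\phi\qquad\text{for all }\phi\in\omega_f.
\]
For fixed $\phi'$, the difference $I^\sharp_{\phi\otimes\phi'}|_{X(V)}-\theta_{\phi'}(1)I_\phi$ is therefore locally constant. It is linear and $\U(V)(\A_f)$-equivariant in $\phi$, so it is zero by Proposition~\ref{prop:primitive}.

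The tangent line of $X(V_2)$ at $z$ is also a subspace of the tangent space of $X(V^\sharp)$, with the same norm, and it is fixed by $\U(V_1)(F_\infty)$. Using (b), the same argument gives
\[
I^\sharp_{\phi_0\otimes\phi_1\otimes\phi'}\big|_{X(V_2)}=\theta_{\phi_1}(1)\,I^{(2)}_{\phi_0\otimes\phi'}.
\]
We conclude by evaluating $I^\sharp_{\phi_0\otimes\phi_1\otimes\phi'}$ at $[z,1]$ in both ways.
\end{proof}

\begin{proof}[Proof of points (1) and (2) of Theorem~\ref{thm:main}]
By \eqref{eq:separation}, there is a vector $\phi'$ with $\theta_{\phi'}\neq0$. Hence there is a character $\xi'$ of $T'(F)\backslash T'(\A_f)$ for which the period
\[
\Pi'=\int_{T'(F)\backslash T'(\A_f)}\theta_{\phi'}(t)\,\xi'(t)^{-1}dt
\]
is nonzero. Let $\Pi_1$ be the analogous period of $\theta_{\phi_1}$ against $\xi_1$. We apply Proposition~\ref{prop:seesaw} to all translates of our vectors by $T_0\times T_1\times T'$ and integrate against $(\xi_0\boxtimes\xi_1\boxtimes\xi')^{-1}$. This gives
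\begin{equation}\label{eq:comparison}
\Pi'\cdot P(\phi_0\otimes\phi_1,\xi)=\Pi_1\cdot P^{(2)}(\phi_0\otimes\phi',\xi_0\boxtimes\xi').
\end{equation}
Let $\eta_i$ be the character of $L_i/E_i$. By \eqref{eq:coherent},
\[
|\Pi'|^2=\frac{L(1/2,\chi_{\xi'})}{L(1,\eta_0)}\,\alpha(\phi'),\qquad|\Pi_1|^2=\frac{L(1/2,\chi_1)}{L(1,\eta_1)}\,\alpha(\phi_1).
\]
In particular, $L(1/2,\chi_{\xi'})$ and $\alpha(\phi')$ are nonzero.

Now apply Proposition~\ref{prop:plane} over the base field $E_0$. If $\alpha(\phi_0)=0$, it shows that the right-hand side of \eqref{eq:comparison} is zero. Otherwise it shows that $L(1/2,\chi_0)=0$ and that
\[
[L_0:\Q]\,\|P^{(2)}(\phi_0\otimes\phi',\xi_0\boxtimes\xi')\|^2=\frac{L'(1/2,\chi_0)L(1/2,\chi_{\xi'})}{L(1,\eta_0)^2}\,\alpha(\phi_0)\alpha(\phi').
\]
Taking norms in \eqref{eq:comparison} and dividing by $|\Pi'|^2$, we get
\[
[L_0:\Q]\,\|P(\phi_0\otimes\phi_1,\xi)\|^2=\frac{L'(1/2,\chi_0)L(1/2,\chi_1)}{L(1,\eta_0)L(1,\eta_1)}\,\alpha(\phi_0)\alpha(\phi_1).
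\]
This proves both points for pure tensors. The two sides of \eqref{eq:main} are Hermitian forms in $\phi$, so the general case follows by polarizing in $\phi_0$ and in $\phi_1$.
\end{proof}

\subsection{Non-vanishing criterion for CM cycles}\label{ss:criterion}

\begin{proof}[Proof of point (3) of Theorem~\ref{thm:main}]
If $P(\,\cdot\,,\xi)\neq0$, the zero is simple by points (1) and (2). Conversely, suppose that the zero is simple, so that $\chi_\xi$ has root number $-1$.

The form $\alpha$ is a product of local forms, indexed by the finite places $w$ of $E$. At a split place the local form is the square of the absolute value of a Tate integral, so it is nonzero. At a nonsplit place it is nonzero exactly when $\xi_w$ occurs in the Weil representation of the line $V_{\lambda,w}$. We now use the dichotomy for $\U_1\times\U_1$; see \cite{Rog,HKS} and \cite[Theorem 1.2]{BFGYYZ}. At every place $w$, archimedean or not, $\xi_w$ occurs for exactly one class $\lambda_w\in E_w^\times/\Nm(L_w^\times)$, and $\prod_w\eta_w(\lambda_w)$ is the root number of $\chi_\xi$.

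By \eqref{eq:fock}, $\lambda_w>0$ at the archimedean places. After changing the sign at one place $w_0$ above $v_0$, the product becomes $1$, so the classes come from an element $\lambda\in E^\times$. For this $\lambda$ we have $\alpha\neq0$, and \eqref{eq:main} gives $P(\,\cdot\,,\xi)\neq0$.
\end{proof}

Suppose now that $n=3$ and $\xi=1$. The map $\phi\mapsto P(\phi,1)$ factors through the coinvariants of $\omega_f$ under $Z(\A_f)$. These form a representation $\bigotimes_v\sigma_v^{\epsilon_v}$ of $\PU_3(\A_f)$, whose factors are members of the local Howe--PS packets of $\chi$ \cite[\S4.2]{AHRR}. The form $\alpha$ is nonzero exactly when every $\sigma_v^{\epsilon_v}$ has a nonzero $T(F_v)$-invariant functional. These are the local periods which compute Fourier coefficients on $G_2$ in \cite[\S6.3]{AHRR}.

\begin{corollary}\label{cor:G2}
Let $\tau$ be the automorphic induction of $\chi$, and suppose that $L(1/2,\tau)=0$. For every totally real cubic \'etale $F$-algebra $E$, with $V$ and $T$ as above,
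\[
[L_0:\Q]\cdot\|P(\phi,1)\|^2=\frac{L'(1/2,\tau)\,L(1/2,\tau\otimes\rho_E)}{L(1,\eta)}\,\alpha(\phi).
\]
\end{corollary}

\begin{proof}
The representation $\rho_E$ is dihedral or a sum of characters, so $L(s,\tau\otimes\rho_E)$ is holomorphic at $s=1/2$. The result follows from \eqref{eq:main} and the factorization of $L(s,\chi\circ\Nm_{L/K})$.
\end{proof}

\section{Non-vanishing of central derivatives}\label{sec:nonvanishing}

In this section we prove Theorem~\ref{thm:nonvanishing}, so $n\geq3$. In Section~\ref{ss:jets} we show that the theta one-forms separate $2$-jets at a finite level. In Section~\ref{ss:ML} we deduce that their primitives take many linearly independent values on every large set of algebraic points. In Section~\ref{ss:orbits} we place the CM points of all the fields $E$ on finitely many varieties and conclude.

\subsection{Jets of theta one-forms}\label{ss:jets}

\begin{lemma}\label{lem:jets}
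If $U$ is small enough, then at every point $x\in X_U(\C)$ the local holomorphic antiderivatives of the forms $\Omega_\phi$, for $\phi\in\omega_f^U$, span $\fk m_x/\fk m_x^3$. Here $\fk m_x$ is the maximal ideal of the local ring at $x$.
\end{lemma}

\begin{proof}
We first fix a point of $\cl D\times G(\A_f)$ and allow all $\phi\in\omega_f$. We may assume that the point is $(z,1)$. The dual of $\fk m/\fk m^3$ is $\fk p^+\oplus\Sym^2\fk p^+$, acting by right derivatives. An element $p+\sum_ip_ip_i'$ sends the antiderivative of $\Omega_\phi$ to $\theta(\phi_\infty\otimes\phi)$, where
\[
\phi_\infty=j(p)+\sum_i\omega(p_i)j(p_i').
\]
By \eqref{eq:separation}, it suffices to show that this $\cl K$-equivariant map $\fk p^+\oplus\Sym^2\fk p^+\to\omega_\infty$ is injective. The two summands are irreducible and non-isomorphic, and $j$ is injective. By \eqref{eq:Ktypes}, $\fk p^-$ kills $j(\fk p^+)$. If $\fk p^+$ killed it too, then $j(\fk p^+)$ would be a nontrivial finite-dimensional unitary representation of $\SU(n-1,1)$, which is impossible.

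Now fix a neat subgroup $U_0$, and let $U$ be open and normal in $U_0$. The forms $\Omega_\phi$ are algebraic, so the set of points of $X_U$ where the assertion fails is Zariski closed. It is stable under $U_0$, and hence it is the preimage of a closed subset of $X_{U_0}$. These closed subsets decrease with $U$, and their intersection is empty by the first paragraph. So one of them is empty. The assertion then also holds at all smaller levels.
\end{proof}

\subsection{A counting problem}\label{ss:ML}

We use the following theorem of R\'emond \cite{Rem}, which makes quantitative a theorem of Faltings. Let $A$ be an abelian variety over $\Qb$ and let $Y\subset A$ be a closed subvariety. There is a constant $C_0$ such that, for every subgroup $\Gamma\subset A(\Qb)$ of finite rank, $Y(\Qb)\cap\Gamma$ is covered by at most $C_0^{\rank\Gamma+1}$ translates of abelian subvarieties, each contained in $Y$.

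Let $U$ be as in Lemma~\ref{lem:jets}. For $x\in X_U(\Qb)$, let $I(x)\in\Hom(\omega_f^U,\cl M)$ be the map $\phi\mapsto I_\phi(x)$.

\begin{proposition}\label{prop:count}
There is a constant $C_1$ such that every affine subspace of $\Hom(\omega_f^U,\cl M)$ of dimension $r$ contains $I(x)$ for at most $C_1^{r+1}$ points $x\in X_U(\Qb)$.
\end{proposition}

\begin{proof}
We may work on one connected component $X^0$. Let $\Theta$ be the space of restrictions to $X^0$ of the forms $\Omega_\phi$ with $\phi\in\omega_f^U$. Let $A$ be the quotient of the Albanese variety of $X^0$ by the largest abelian subvariety on which $\Theta$ vanishes. We have a morphism $f:X^0\to A$, and $\Theta\subset H(A)$. By Lemma~\ref{lem:jets}, $f$ is unramified, so its fibres have bounded size.

Let $\Xi\subset X^0(\Qb)$ be the set of points to be counted. Let $\Gamma$ be the group generated by the differences $f(x)-f(y)$ with $x,y\in\Xi$. We claim that
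\begin{equation}\label{eq:rank}
\rank\Gamma\leq2r\dim A.
\end{equation}
By hypothesis, the image of $\Gamma\otimes\C$ in $\Hom(\Theta,\cl M)$ has dimension at most $r$. The pairing is defined over $\Q$, so the same holds for every conjugate of $\Theta$ under $\Aut(\C)$. The sum $\Theta'$ of these conjugates is defined over $\Q$, and it is the sum of at most $2\dim A$ of them. Hence the image of $\Gamma\otimes\C$ in $\Hom(\Theta',\cl M)$ has dimension at most $2r\dim A$. This last map is defined over $\Q$. It is injective on $\Gamma\otimes\Q$ by Lemma~\ref{lem:M}(1) and the choice of $A$. This proves \eqref{eq:rank}.

It remains to show that $\#f^{-1}(\Gamma')\leq C_2^{\rank\Gamma'+1}$ for all subgroups $\Gamma'\subset A(\Qb)$, with $C_2$ independent of $\Gamma'$. Let $X'\subset X^0$ be a closed irreducible subvariety. Let $Y$ be the closure of $f(X')$, and let $Y^\circ\subset f(X')$ be dense and open in $Y$.

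Suppose that $Y$ contains a translate of an abelian subvariety of dimension $k\geq1$ that meets $Y^\circ$. Then some irreducible subvariety $X''\subset X'$ of dimension $k$ maps into this translate. So the restriction of $\Theta$ to $X''$ has dimension at most $k$. But Lemma~\ref{lem:jets}, at a smooth point of $X''$, shows that it has dimension at least $k+k(k+1)/2$. This is a contradiction.

R\'emond's theorem therefore bounds $\#(Y^\circ\cap\Gamma')$ by $C_0^{\rank\Gamma'+1}$. The complement of $f^{-1}(Y^\circ)$ in $X'$ is a proper closed subset that does not depend on $\Gamma'$. We conclude by Noetherian induction on $X'$.
\end{proof}

\subsection{Orbits of CM points}\label{ss:orbits}

Fix $v_0$, and let $E$ be as in Theorem~\ref{thm:nonvanishing}. We write $\fk d$ for relative differents. All constants below are independent of $E$.

\begin{lemma}\label{lem:lattice}
There are an element $\lambda\in E^\times$, negative at exactly one archimedean place, which lies above $v_0$, and a fractional ideal $\fk b$ of $L$, such that the Hermitian $\cl O_K$-lattice $\fk b\subset V_\lambda$ belongs to one of finitely many isometry classes.
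\end{lemma}

\begin{proof}
Let $\fk q$ be a prime of $E$ above $v_1$ that does not split in $L$. By class field theory, the norms of ideals of $L$ form a subgroup of index at most two in the narrow class group of $E$. If the index is two, then $L/E$ is unramified at all finite places, and the inert prime $\fk q$ lies outside this subgroup.

Fix a positive integer $d\in\fk d_{K/F}$. By the above, there are $\lambda$ with the prescribed signs, an ideal $\fk b$ and $i\in\{0,1\}$ such that $\lambda\,\Nm_{L/E}(\fk b)\,\fk d_{E/F}=d\,\fk q^i$. The dual lattice of $\fk b$ is $\fk b\fk c^{-1}$, where
\[
\fk c=\lambda\,\fk b\fk b^c\,\fk d_{L/K}=d\,\fk q^i\,\fk d_{L/E}\,\fk d_{K/F}^{-1}.
\]
This ideal is integral. Its norm is bounded, because $\fk d_{L/E}$ divides $\fk d_{K/F}$. By reduction theory, there are only finitely many integral Hermitian lattices of rank $n$ with bounded index in their duals.
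\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Choose $N$ so that, for each lattice in the finite list of Lemma~\ref{lem:lattice}, the principal congruence subgroup $U$ of level $N$ satisfies Lemma~\ref{lem:jets}. Choose $C_1\geq2$ so that Proposition~\ref{prop:count} holds for all these lattices. Identify $\fk b\subset V_\lambda$ with one of them. Since $\fk b$ is an invertible $\cl O_L$-module, we have $T(\A_f)\cap U=T(N)$. Put
\[
\cl G=T(F)\backslash T(\A_f)/T(N).
\]

The map $\cl G\to X_U(\Qb)$ given by $t\mapsto[z,t]$ is injective. Indeed, if $g\in G(F)$ fixes $z$, then it fixes all the conjugates of $z$ under $\Aut(\C/K)$. As $L$ is a field, these are all the eigenlines of $L$. So $g$ commutes with $L$ and lies in $T(F)$.

The group $\cl G$ surjects onto $\Cl(L)^{1-c}$. The number of places ramified in $L/E$ is bounded, so the ambiguous class number formula gives $\#\Cl(L)^{1-c}\gg h_L/h_E$. The regulators of $L$ and $E$ have bounded ratio and $d_L\geq d_E^2$. Hence the Brauer--Siegel theorem gives
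\begin{equation}\label{eq:size}
\#\cl G\gg d_E^{1/3}.
\end{equation}

Let $\Sigma$ be the set of characters $\xi$ of $\cl G$ such that $P(\,\cdot\,,\xi)$ is nonzero on $\omega_f^U$. By Theorem~\ref{thm:main}, $L(s,\chi_\xi)$ has a simple zero at $s=1/2$ for every $\xi\in\Sigma$. Fourier inversion on $\cl G$ gives
\[
I([z,t])=\frac12\sum_{\xi\in\Sigma}\xi(t)\,P(\,\cdot\,,\xi)\qquad\text{in }\Hom(\omega_f^U,\cl M).
\]
So all these values lie in a subspace of dimension at most $\#\Sigma$. Proposition~\ref{prop:count} gives $\#\cl G\leq C_1^{\#\Sigma+1}$, and the first point follows from \eqref{eq:size}.

The same formula shows that $t\mapsto I([z,t])$ is constant on the common kernel of the characters in $\Sigma$. By Proposition~\ref{prop:count} with $r=0$, this kernel has at most $C_1$ elements. Its order is the index of the subgroup generated by $\Sigma$, which proves the second point.

Finally, if $n$ is odd, some place of $E$ above $v_1$ has odd local degree. If $v_1$ does not split in $K$, that place does not split in $L$.
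\end{proof}

\end{document}
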